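\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}

\newcommand{\eps}{\varepsilon}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\sgn}{\operatorname{sgn}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\title{\bf The optimal noise scaling in the sharp interface limit of the
stochastic Cahn-Hilliard equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

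\begin{document}
\maketitle

\begin{abstract}
We prove that the two dimensional Cahn-Hilliard equation with space-time white
noise of strength $\eps^\sigma$ converges to the deterministic
Mullins-Sekerka/Hele-Shaw problem for every $\sigma>0$, as long as that problem
has a smooth solution. Ba\v{n}as, Yang and Zhu obtained this limit for
$\sigma>\frac{107}{12}$. The range $\sigma>0$ is optimal, and for
$\sigma\le\frac12$ so is the exponent in our rate of convergence. We also lower
the threshold for regularized divergence-type noise from $\frac{26}{3}$ to $1$.
\end{abstract}

\noindent{\bf Keywords}: stochastic Cahn-Hilliard equation, space-time white
noise, sharp interface limit, Mullins-Sekerka/Hele-Shaw problem, Liouville
theorem.

\section{Introduction}\label{s1}

Let $\cD=(0,1)^2$ and $f=F'$, where $F(u)=\frac14(u^2-1)^2$. This paper concerns
the stochastic Cahn-Hilliard equation
\begin{equation}\label{CH}
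\begin{aligned}
\mathrm{d}u^\eps&=\Delta w^\eps\dd t+\eps^\sigma\dd\cW
 &&\text{in }\cD_T:=(0,T)\times\cD,\\
w^\eps&=\mu(u^\eps):=-\eps\Delta u^\eps+\tfrac1\eps f(u^\eps)&&\text{in }\cD_T,\\
\partial_nu^\eps&=\partial_nw^\eps=0&&\text{on }(0,T)\times\partial\cD,\\
u^\eps(0)&=u_0^\eps&&\text{in }\cD .
\end{aligned}
\end{equation}
It describes phase separation in a binary alloy subject to fluctuations
\cite{Cook}. The concentration $u^\eps$ is close to $\pm1$ except in a layer of
width of order $\eps$, and $w^\eps$ is the chemical potential.

Without noise, Alikakos, Bates and Chen \cite{ABC} proved that for well prepared
data the layer converges as $\eps\to0$ to a curve $\Gamma_t$, and $w^\eps$ to a
function $v$, which solve the Mullins-Sekerka/Hele-Shaw problem
\begin{equation}\label{MS}
\left\{
\begin{aligned}
\Delta v&=0&&\text{in }\cD\setminus\Gamma_t,\\
\partial_nv&=0&&\text{on }\partial\cD,\\
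v&=-\lambda H&&\text{on }\Gamma_t,\\
\cV&=-\tfrac12(\partial_nv^+-\partial_nv^-)&&\text{on }\Gamma_t,
\end{aligned}\right.
\end{equation}
provided that its solution is smooth. Here $\lambda=\sqrt2/3$, the phase $-1$
fills the region $\cD_t^-$ enclosed by $\Gamma_t$, and the normal $n$ of
$\Gamma_t$ points out of $\cD_t^-$. The curvature $H$ is positive for a circle,
$\cV$ is the velocity in the direction $n$, and $v^+,v^-$ are the outer and inner
restrictions of $v$. (Many papers write \eqref{MS} for $-v$. The motion is the
same.)

The question is how small the noise must be for this limit to persist.
Antonopoulou, Bl\"omker and Karali \cite{ABK} showed that $\sigma>\frac{23}3$
suffices for spatially correlated noise. For space-time white noise, Ba\v{n}as,
Yang and Zhu \cite{BYZ} showed that $\sigma>\frac{107}{12}$ suffices, and listed
$\sigma\le1$ as an open problem.

We prove that the limit is \eqref{MS} for every $\sigma>0$
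(Theorem \ref{main}). For any $\gamma<\min\{\sigma,\frac12\}$, outside an event
of stretched exponentially small probability, the zero set of $u^\eps(t)$ stays
within distance $O(\eps^\gamma)$ of $\Gamma_t$ for all $t\le T$. Moreover
$u^\eps(t)$ is uniformly $O(\eps^{1/2+\gamma})$-close to the standard transition
profile around a curve which is close to $\Gamma_t$ in $C^{3/2}$. For
$\sigma\le0$ the pair $(u^\eps,w^\eps)$ does not converge to the deterministic
limit (Remark \ref{sharp}).

The proofs in \cite{ABK,BYZ} linearize around the deterministic approximate
solution $u_A^\eps$ of \cite{ABC}. One expects the noise to displace the layer by
about $\eps^\sigma$. For $\sigma<1$ this exceeds its width, so that
$u^\eps-u^\eps_A$ should not even be small pointwise. We therefore compare
$u^\eps$ with a profile around an unknown graph $h$ over $\Gamma_t$, and improve
an assumed bound on $h$ and on the remainder in three regions.
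\begin{itemize}
\item On scales well above $\eps$, averaging $w^\eps$ across the layer gives a
third order parabolic equation for $h$. The graph is only about
$\frac12$-H\"older in time, which is the borderline for Young integration. This
costs powers of $|\log\eps|$, which the smallness of the noise absorbs.
\item Near the layer and on scales close to $\eps$, a quantitative Liouville
theorem shows that the solution is much closer to a planar front than assumed.
\item Away from the layer, the equation is a perturbation of the heat equation,
and we use the maximum principle.
\end{itemize}
This argument uses neither $u_A^\eps$ nor the spectral estimate of \cite{ABC}.

Several of its ingredients are borrowed. Subtracting a stochastic convolution
follows \cite{DPD,BYZ}, although we build it from the full linearization at
$\pm1$. Following a random front is the usual approach in one dimension
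\cite{Fun,ABK1,BBB}. The identity that produces the curvature is the one behind
the Gibbs-Thomson relation in \cite{LM}. The bisection in time is Young's
argument \cite{Young,Gub}. Deriving regularity from a Liouville theorem is in the
spirit of \cite{Simon}.

The same proof covers the regularized and renormalized equation with
divergence-type noise studied in \cite{BYZ}. If the regularization length is at
least of order $\eps^{\iota/2}$, we need $\sigma>\max\{1,\iota/2\}$, where
\cite{BYZ} needs $\sigma>\frac{26}3+\iota$.

Section \ref{s2} reviews related work, and Section \ref{s3} sets up the geometry.
Section \ref{s4} contains the Main Theorem and its proof. Section \ref{s5} treats
the divergence-type noise.

\section{Overview of existing results}\label{s2}

Ba\v{n}as and Mukam \cite{BM} extended the white noise result of \cite{BYZ} to
three dimensions and to $L^4$ and fractional Sobolev norms. Their proof also
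rests on the spectral estimate at $u_A^\eps$ and requires $\sigma$ to be large.

For small $\sigma$ the closest work is that of Yang and Zhu \cite{YZ}. They assume
that the covariance $Q$ of the noise satisfies
$\operatorname{Tr}(-\Delta Q)<\infty$, which excludes white noise. For
$\sigma>\frac12$ they obtain subsequential limits that are weak solutions in the
varifold sense of Chen \cite{Chen}, and they identify the limit in the radially
symmetric case for $\sigma\ge\frac12$. If the noise is also smoothed in time,
their results extend to $\sigma>0$.

It was conjectured in \cite{ABK} that at $\sigma=1$ the Wiener process appears in
the boundary condition on $\Gamma_t$. The results of \cite{YZ} and the simulations
in \cite{ABNP} point to $\sigma=0$ as the critical value instead. Theorem
\ref{main} allows any bounded covariance. It thus rules out that conjecture on the
square, without a symmetry assumption.

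In one dimension the random motion of Cahn-Hilliard fronts was studied in
\cite{ABK1,BBB}. For the stability of deterministic planar fronts, which involves
the linear operator of our Liouville theorem, see \cite{KKT,How}. For
Allen-Cahn equations, Xu and Zhou \cite{XZ} recently derived a stochastic
curvature flow whose noise is white in time and smooth in space. We do not
address the limit of \eqref{CH} at $\sigma=0$, or the three dimensional problem.

\section{Notations and preliminaries}\label{s3}

We assume throughout that $(v,\Gamma_t)_{t\in[0,T]}$ is a smooth solution of
\eqref{MS}, with each $\Gamma_t\subset\cD$ a simple closed curve. For local
existence see \cite{CHY,ES}. Constants in $\lesssim$ and $O(\cdot)$ depend only on
this solution and on the exponents and constants in our hypotheses. We always take
$\eps$ sufficiently small, write $\|\cdot\|$ for the supremum norm, and put
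\[
\Lambda:=|\log\eps|,\qquad \bar u(t):=1-2\chi_{\cD_t^-}.
\]

Functions on $\cD$ are extended evenly and $2$-periodically to $\R^2$. Equations
with Neumann conditions are understood in the sense of distributions for these
extensions. We write $m(g)$ for the mean of $g$, and
$\Delta^{-1}g=-\int_\cD G(\cdot,y)g(y)\dd y$ for the mean zero function with
Laplacian $g-m(g)$. The function $G(x,y)+\frac1{2\pi}\log|x-y|$ is smooth in
$\cD\times\cD$. The orthonormal cosine eigenfunctions of $-\Delta$ are $e_j$,
$j\in\mathbb N_0^2$, with eigenvalues $\lambda_j=\pi^2|j|^2$.

Let $\bS=\R/2\pi\mathbb Z$. Let $X_t:\bS\to\Gamma_t$ be a counterclockwise
parametrization of constant speed $\ell(t)$, smooth in $(t,s)$. In a tube of fixed
width around $\Gamma_t$ we use the coordinates
\[
\Phi_t(s,\rho)=X_t(s)+\rho\, n,\qquad J=\ell(1+\rho H),\qquad
\Delta=J^{-1}\partial_\rho J\partial_\rho+J^{-1}\partial_sJ^{-1}\partial_s .
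\]
Let $P_k$, $k=1,2,4,\dots$, be smooth Littlewood-Paley projections on $\bS$, with
$P_1$ containing the constants. Let $|\partial|=(-\partial_s^2)^{1/2}$. Recall that
$\|h\|_{C^{3/2}}\simeq\sup_kk^{3/2}\|P_kh\|$. If $\|g\|\lesssim1$, $i\in\{1,2\}$,
and the $i$-th differences of $g$ with step $r$ are $O(r^i\log(2+1/r))$, then
\begin{equation}\label{LP}
\|P_kg\|\lesssim k^{-i}\log(2k)\lesssim\Lambda(k^{-i}+\eps^i).
\end{equation}

Define $G_tg(s)=\int_\bS G(X_t(s),X_t(s'))g(s')\dd s'$. Problem \eqref{MS} gives
$\partial_t\bar u=\Delta v$, and hence
\begin{equation}\label{MS2}
2\ell\,G_t\cV+m(v)=-\lambda H,\qquad \int_\bS\cV\dd s=0 .
\end{equation}

\begin{lemma}\label{lN}
There are operators $\cN_t$ with $\cN_t1=0$ and $2\cN_tG_tg=g$ for all $g$ of mean
zero, such that $\cN_t-|\partial|$ is smoothing, uniformly in $t$. In particular
\begin{equation}\label{Nbound}
\|P_k\cN_tg\|\lesssim k\|P_kg\|+k^{-1}\sup_jj^{-2}\|P_jg\| .
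\end{equation}
\end{lemma}

\begin{proof}
The kernel of $G_t$ is $-\frac1{2\pi}\log|2\sin\frac{s-s'}2|$ plus a smooth
function. On functions of mean zero, $2|\partial|G_t$ is therefore the identity
plus a smoothing operator. It is injective there, because $\int gG_tg$ is the
Dirichlet energy of the single layer potential of $g$. By the Fredholm alternative
it has an inverse of the same form, which depends continuously on $t$. Take
$\cN_t=(2|\partial|G_t)^{-1}|\partial|$.
\end{proof}

We now define the profile around a graph. Let $\theta(z)=\tanh(z/\sqrt2)$, so that
$\theta''=f(\theta)$ and $\int\theta'^2=2\lambda$. Interpolating smoothly between
$\theta$ and $\sgn z$ on $\Lambda^2/2\le|z|\le\Lambda^2$ gives an odd
nondecreasing function $\theta_\eps$ that equals $\sgn z$ for $|z|\ge\Lambda^2$.
The difference $\theta_\eps-\theta$ and its derivatives are smaller than any power
of $\eps$, and we do not display the errors they cause. For $h\in C^3(\bS)$ with
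$\|h\|$ small, put
\[
J_h=J(s,h(s)),\qquad\beta=(1+h'^2/J_h^2)^{-1/2},\qquad
d=\beta(s)(\rho-h(s)),\qquad U_t[h]=\theta_\eps(d/\eps),
\]
and extend $U_t[h]$ by $\pm1$ outside the tube. The factor $\beta$ makes
$|\nabla d|=1$ on the graph of $h$. We measure $h$ by
\[
\|h\|_\eps:=\sup_kk^{3/2}\|P_kh\|+\eps^{1/2}\|h''\|+\eps^{3/2}\|h'''\| .
\]
The level curves of $U=U_t[h]$ are $\xi^z(s)=\Phi_t(s,h^z(s))$, where
$h^z=h+\eps z/\beta$ and $|z|\le\Lambda^2$. With the probability measure
$p(\mathrm dz)=\frac12\theta_\eps'(z)\dd z$ we have
\begin{equation}\label{layer}
U=\int\sgn(\rho-h^z(s))\,p(\mathrm dz).
\end{equation}
The average of a function $g$ across the layer is
\[
\cT g(s):=\frac12\int g\,\partial_\rho U\dd\rho=\int g(\xi^z(s))\,p(\mathrm dz).
\]
The first expression also defines $\cT g$, as a distribution on $\bS$, when $g$ is
a distribution of order two.

From now on $\gamma\in(0,\frac12)$ is fixed, and
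\begin{equation}\label{eta}
\eps^\gamma\le\eta\le\Lambda\eps^\gamma,\qquad a:=\eps^{1/2}\eta,\qquad
b_k:=\eta+\eta^2k^{1/2}+ak+\eps ak^2 .
\end{equation}

\begin{lemma}\label{lGT}
Let $\|h\|_\eps\lesssim\eta$ and $U=U_t[h]$, and let $\psi$ be continuous with
$\|\psi\|\lesssim a$. Then $\|h^z\|_{C^{3/2}}\lesssim\eta$ for $|z|\le\Lambda^2$,
and
\begin{gather}
\mu(U+\psi)=-\eps\Delta\psi+O(a/\eps),\qquad\mu(U_t[0])=O(1),\label{mu}\\
\big\|P_k\big(\cT\mu(U+\psi)+\lambda H-\lambda\ell^{-2}h''\big)\big\|
\lesssim b_k\quad\text{for all }k.\label{GT}
\end{gather}
\end{lemma}

\begin{proof}
We have $|h|+|h'|\lesssim\eta$, $|h''|\lesssim a/\eps$ and
$|h'''|\lesssim a/\eps^2$. Thus $|\beta-1|\lesssim\eta^2$,
$|\beta'|\lesssim\eta a/\eps$ and $|\beta''|\lesssim\eta a/\eps^2$. By
interpolation, $\|h^z-h\|_{C^{3/2}}\lesssim\Lambda^2(\eps+\eta^2)\le\eta$. With
$z=d/\eps$,
\[
\mu(U)=\eps^{-1}\theta''(z)(1-|\nabla d|^2)-\theta'(z)\Delta d .
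\]
Here $|\nabla d|^2-1=O(a(1+z^2))$ and $\Delta d=O(a\eps^{-1}(1+|z|))$, while
$d=\rho$ if $h=0$. This gives \eqref{mu}.

To prove \eqref{GT}, integrate by parts in $\rho$ to get
\[
\int\mu(U)U_\rho\dd\rho=-\int\eps\frac{J_\rho}JU_\rho^2\dd\rho
-\partial_s\int\eps J^{-2}U_sU_\rho\dd\rho
+O\Big(\int\eps|U_s|(|U_s|+|U_\rho|)\dd\rho\Big).
\]
We have $\int\eps U_\rho^2\dd\rho=2\lambda\beta$,
$U_s=(-h'+O(\eta a|z|))U_\rho$ and $J_\rho/J=H+O(\eta+\eps|z|)$. Therefore
\[
\cT\mu(U)=-\lambda H+\lambda\,\partial_s(\beta J_h^{-2}h')+\partial_sO(a)+O(\eta),
\qquad\|\beta J_h^{-2}h'-\ell^{-2}h'\|_{C^{1/2}}\lesssim\eta^2 .
\]
Next, $\mu(U+\psi)-\mu(U)=-\eps\Delta\psi+\eps^{-1}f'(U)\psi+O(\eta^2)$, since
$a^2/\eps=\eta^2$. Moving all derivatives off $\psi$ gives
\begin{multline*}
\int\big(-\eps\Delta\psi+\eps^{-1}f'(U)\psi\big)U_\rho\dd\rho
=\partial_s^2O(\eps a)+\partial_sO(a)+O(a)\\
-\eps\int\psi\big[\partial_\rho^2U_\rho+\partial_s^2(J^{-2}U_\rho)
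-\eps^{-2}f'(U)U_\rho\big]\dd\rho .
\end{multline*}
Since $U_\rho=\beta\theta'(z)/\eps$ and $\theta'''=f'(\theta)\theta'$, the square
bracket equals
\[
\eps^{-3}\big(\beta^3(1+h'^2/J_h^2)-\beta\big)\theta'''(z)+O(a\eps^{-3}e^{-|z|}).
\]
The first term vanishes by the definition of $\beta$. The second contributes
$O(a^2/\eps)=O(\eta^2)$. Applying $P_k$ to all these terms yields \eqref{GT}.
\end{proof}

\section{The sharp interface limit for space-time white noise}\label{s4}

Let $W$ be a cylindrical Wiener process on the space $L_0^2$ of mean zero
functions in $L^2(\cD)$. Let $\cW=Q^{1/2}W$, where the covariance $Q$ on $L^2_0$
may depend on $\eps$ and has operator norm $O(1)$. Space-time white noise is the
case $Q=I$.

For continuous initial data, subtracting the stochastic convolution and using the
contraction principle gives a unique continuous solution of \eqref{CH}, which
exists as long as it stays bounded. For $Q=I$ it agrees with the global solution
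of \cite[Theorem 2.1]{DPD}.

\begin{theorem}[\textbf{Main Theorem}]\label{main}
Let $\sigma>0$ and $0<\gamma<\sigma_0:=\min\{\sigma,\frac12\}$. Let $u_0^\eps$ be
continuous with
\begin{equation}\label{data}
\|u_0^\eps-U_0[0]\|\lesssim\eps^{1/2+\sigma_0}.
\end{equation}
There are $C,\kappa,\eps_0>0$ such that for $\eps<\eps_0$, with probability at
least $1-\exp(-\eps^{-\kappa})$, the solution of \eqref{CH} is continuous on
$[0,T]\times\overline\cD$ and the following hold for all $t\in[0,T]$.
\begin{enumerate}
\item[(i)] There is $h_t$ with $\|h_t\|_\eps\le C\eps^\gamma$ and
$\|u^\eps(t)-U_t[h_t]\|_{L^\infty}\le C\eps^{1/2+\gamma}$.
\item[(ii)] The Hausdorff distance between $\{u^\eps(t)=0\}$ and $\Gamma_t$ is at
most $C\eps^\gamma$, and $\|u^\eps(t)-\bar u(t)\|_{L^p}\le C\eps^{\gamma/p}$ for
$1\le p<\infty$.
\item[(iii)] $\big\|\int_0^t(w^\eps-v)\big\|_{L^\infty}\le C\eps^\gamma$.
\end{enumerate}
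\end{theorem}

Condition \eqref{data} holds for all data within $O(\eps)$ of the standard profile
around $\Gamma_0$, such as the data $u_A^\eps(0)$ used in \cite{BYZ}.

\begin{remark}\label{sharp}
Let $Q=I$ and $j\ne0$. Equations \eqref{CH} and \eqref{MS} give
\[
\eps^\sigma\langle W_T,e_j\rangle=\langle u^\eps(T)-\bar u(T),e_j\rangle
-\langle u_0^\eps-\bar u(0),e_j\rangle
+\lambda_j\Big\langle\int_0^T(w^\eps-v),e_j\Big\rangle .
\]
The left side is Gaussian with variance $\eps^{2\sigma}T$. Hence (ii) and (iii)
cannot both hold with $\gamma>\sigma$. If $\sigma\le0$ and
$u^\eps_0\to\bar u(0)$, the two errors cannot both tend to zero in probability,
even weakly.
\end{remark}

\begin{remark}
For $Q=I$ and $\sigma<\frac12$, (iii) cannot be replaced by convergence in
$L^1(0,T;H^{-2})$, the norm used in \cite{BYZ}. Take a test function $\varphi\ne0$
of mean zero, supported in a disc away from all the $\Gamma_t$. By (i),
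$|\langle u^\eps,\varphi\rangle|\lesssim\eps^{1/2+\gamma}$. Cut $[0,T]$ into $N$
equal parts, where $N\to\infty$, and use \eqref{CH} on each. With probability
tending to one,
$\int_0^T|\langle w^\eps,\Delta\varphi\rangle|\ge
c\eps^\sigma\sqrt N-CN\eps^{1/2+\gamma}$. The best $N$ gives
$c\eps^{2\sigma-\gamma-1/2}$, which diverges if $\gamma$ is close to $\sigma$.
\end{remark}

\begin{corollary}
Let $\sigma>0$, assume \eqref{data}, and let $\eps_i\le i^{-c}$ for some $c>0$.
Then almost surely $u^{\eps_i}\to1-2\chi_{\cD_t^-}$ in $L^\infty(0,T;L^p)$ for
every $p<\infty$.
\end{corollary}

\begin{proof}
The probabilities $\exp(-\eps_i^{-\kappa})$ are summable, so the Borel-Cantelli
lemma applies.
\end{proof}

\subsection{The proof of the Main Theorem}

\subsubsection{Estimate for $Z^\eps$}

Let $A_\eps=\eps\Delta^2-\frac2\eps\Delta$, which is the linearization at the pure
phases. Its semigroup is the product of the heat and the biharmonic heat
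semigroups, so it is bounded on $L^\infty$ uniformly in $t$ and $\eps$. Let $\Pi$
be the projection onto the modes $|j|\le\eps^{-2}$, and put
\[
Z^\eps(t)=\eps^\sigma\int_0^te^{-(t-t')A_\eps}\dd\cW_{t'},\qquad
B=\eps^\sigma\Delta^{-1}\Pi\cW .
\]

\begin{lemma}\label{lZ}
Let $0<\nu<\sigma$. With probability at least $1-\exp(-\eps^{\nu-\sigma})$, on
$[0,T]$,
\begin{gather*}
\|Z^\eps\|\le\eps^{\nu+1/2},\qquad\|(1-\Pi)Z^\eps\|\le\eps^{\nu+1},\qquad
\|\eps^\sigma\Delta^{-1}\cW\|\le\eps^\nu,\\
\|\nabla B(t')-\nabla B(t)\|\le\eps^\nu(t'-t)^{1/2}\quad
\text{whenever }t'-t\ge\eps^3 .
\end{gather*}
\end{lemma}

\begin{proof}
The eigenvalues of $A_\eps$ are $\omega_j\simeq\eps|j|^4+|j|^2/\eps$. Consider the
four centered Gaussian fields above, the last divided by $(t'-t)^{1/2}$. Their
pointwise variances are at most $C\eps^{2\sigma}$ times, respectively,
\[
\sum_{j\ne0}\omega_j^{-1}\lesssim\eps\Lambda,\qquad
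\sum_{|j|>\eps^{-2}}\omega_j^{-1}\lesssim\eps^3,\qquad
\sum_{j\ne0}\lambda_j^{-2}\lesssim1,\qquad
\sum_{0<|j|\le\eps^{-2}}\lambda_j^{-1}\lesssim\Lambda .
\]
The variance of an increment of any of these fields is at most $\eps^{-C}$ times
the distance of the parameters to the power $\frac14$. For the first two this
follows from $\sum_{j\ne0}(\omega_j^{-3/4}+|j|\omega_j^{-1})\lesssim\eps^{-1}$, and
for the others it is immediate. By Dudley's bound, each expected supremum is at
most $C\Lambda^{1/2}$ times the above bound for the standard deviation. The
Borell-TIS inequality then bounds the probability of failure by
$C\exp(-c\eps^{2(\nu-\sigma)}/\Lambda)$.
\end{proof}

\subsubsection{The decomposition of the solution}

The rest of the proof is pathwise. We state its outcome in a form that also
serves in Section \ref{s5}.

\begin{proposition}\label{det}
Let $\gamma<\nu\le\frac12$ and $T'\le T$. Let $u,Z,B,r^\eps$ be continuous on
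$[0,T']\times\overline\cD$, with $m(B)=0$, $u(0)-Z(0)=U_0[0]$ and
\begin{equation}\label{path}
\partial_t(u-\Delta B)=\Delta w,\qquad w=\mu(u)+r^\eps,\qquad
\partial_t(Z-\Delta B)=-A_\eps Z .
\end{equation}
Assume that $\|Z\|\lesssim\eps^{\nu+1/2}$, that
$|r^\eps|\lesssim\eps^\nu(1+u^2)$, and that
$\|\nabla B(t')-\nabla B(t)\|\lesssim\eps^\nu(t'-t)^{1/2}$ for $t'-t\ge\eps^3$.
Then for small $\eps$ and each $t\le T'$ there is $h_t$ with
\[
\|h_t\|_\eps+\eps^{-1/2}\|u(t)-U_t[h_t]\|+\Big|\int_0^tm(w-v)\Big|
\lesssim\eps^\gamma .
\]
The constant and the required smallness of $\eps$ do not depend on $T'$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}, given Proposition \ref{det}]
Fix $\nu\in(\gamma,\sigma_0)$ and work on the event of Lemma \ref{lZ}. Put
$Z^\sharp=(1-\Pi)Z^\eps$ and
\begin{gather*}
u=u^\eps-Z^\sharp,\qquad Z=\Pi Z^\eps+e^{-tA_\eps}(u_0^\eps-U_0[0]),\\
r^\eps=\eps^{-1}\big(f(u+Z^\sharp)-f(u)-2Z^\sharp\big).
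\end{gather*}
The proposition applies on every interval on which the continuous solution
exists. It excludes blow-up and gives (i), which implies (ii). Since
$m(w^\eps)=m(w)$, it also bounds the mean of the function in (iii). The remaining
part of that function is
\[
\Delta^{-1}\big(u^\eps(t)-\bar u(t)\big)-\Delta^{-1}\big(u_0^\eps-\bar u(0)\big)
-\eps^\sigma\Delta^{-1}\cW_t .
\]
This is $O(\eps^\gamma)$. Indeed, $u^\eps-\bar u$ is bounded, it is
$O(\eps^\gamma)$ outside $\{|\rho|\le C\eps^\gamma\}$, and the integrals of
$|G(x,\cdot)|$ over the curves $\rho=\text{const}$ are uniformly bounded.
\end{proof}

We turn to Proposition \ref{det}. Let $Y=u-Z$. For a small fixed $c_0$, define
\[
\mathcal E(t)=\inf_{\|h\|_\eps\le c_0}
\Big(\|h\|_\eps+\eps^{-1/2}\|Y(t)-U_t[h]\|\Big).
\]
For fixed $\eps$ this is the infimum of an equicontinuous family of functions of
$t$. So $\mathcal E$ is continuous, and $\mathcal E(0)=0$. For a constant $K\ge1$,
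to be chosen at the end, let
\[
\eta(t)=\eps^\gamma e^{Kt},\qquad
T_\eps=T'\wedge\inf\{t:\mathcal E(t)\ge\eta(t)\}.
\]
For small $\eps$ every $\eta(t)$ satisfies \eqref{eta}. In particular, the
implicit constants below do not depend on $K$.

For each $t\le T_\eps$ choose $h_t$, with $h_0=0$, such that $U_t:=U_t[h_t]$
satisfies
\begin{equation}\label{boot}
\|h_t\|_\eps+\eps^{-1/2}\|Y(t)-U_t\|\le2\eta(t).
\end{equation}
We write $\cT_t$ and $\xi_t^z$ for the associated objects, and put
\[
\xi_t=\xi_t^0,\qquad\psi(t)=u(t)-U_t,\qquad q=\Delta^{-1}\psi-B .
\]
Extend $Y$, $U_t$ and $\xi_t$ to $t<0$ by their values at $0$. Then
\begin{equation}\label{Y}
\partial_tY=\Delta\big(\mu(Y)+g/\eps\big)\quad\text{for }t<T_\eps,\qquad
\|g\|\lesssim\eps^{\nu+1/2}.
\end{equation}
Here $g=f(u)-f(Y)-2Z+\eps r^\eps$ for $t>0$, and $g=-\eps\mu(U_0)$ for $t<0$.

Unless stated otherwise, we fix $t_1\le T_\eps$, consider only times up to $t_1$,
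and write $\eta=\eta(t_1)$ and $a=\eps^{1/2}\eta$. Thus $\|\psi\|\lesssim a$.

\begin{lemma}\label{lstep}
If $0\le t\le t'\le t+\eps^3$, then $\|u(t')-U_t\|\lesssim a$ and
$\|h_{t'}-h_t\|\lesssim\eps a$.
\end{lemma}

\begin{proof}
Keep $t$ fixed. By \eqref{Y} and \eqref{mu}, $\phi=Y-U_t$ solves
$(\partial_{t'}+\eps\Delta^2)\phi=\eps^{-1}\Delta O(|\phi|+a)$. The operator
$\Delta e^{-\eps\tau\Delta^2}$ has norm $O((\eps\tau)^{-1/2})$ on $L^\infty$. So
Duhamel's formula and the singular Gronwall lemma give $\|\phi(t')\|\lesssim a$.
This proves the first bound and shows that $|U_t(\xi_{t'}(s))|\lesssim a$. The
$\Phi_t$-coordinates of $\xi_{t'}(s)$ are $(s,h_{t'}(s))+O(\eps^3)$, and the
second bound follows.
\end{proof}

\subsubsection{Estimate for the interface up to $T_\eps$}

A \emph{grid interval} is an interval $[t,t']$ with endpoints $t<t'$ in
$\eps^3\mathbb N_0$. For such an interval, $\delta$ denotes the increment of a
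quantity from $t$ to $t'$, and
\[
\tau=t'-t,\qquad D=\|\delta h\|+\eta\tau^{1/2}.
\]
Note that $D\ge\eps a$. A hat denotes evaluation at the preceding grid point, so
$\hat h$ is piecewise constant in time. Let $\tau_*=\eps^{3\gamma/2}$. We call a
grid interval \emph{regular} if $\tau\le2\tau_*$ and if the inequality
$D\le2\Lambda^{13}\eta\tau^{1/2}$ holds for it and for all its grid subintervals.
Lemma \ref{ltime} will show that the second condition is automatic. On a regular
interval,
\begin{equation}\label{quad}
\Lambda^2(D+\tau)^2\lesssim\eta\tau .
\end{equation}

Consider a regular interval. By interpolation,
$\|\delta h'\|\lesssim\|\delta h\|/\eps+a\lesssim D/\eps$, and so
$\|\delta\beta\|\lesssim\eta D/\eps$. Hence
\begin{equation}\label{incr}
\|\delta h^z-\delta h\|\lesssim\Lambda^2\eta D,\qquad
\|\delta\xi^z\|+\eps\|\delta U\|\lesssim D+\tau .
\end{equation}
The curves $\xi^{z,\vartheta}=\xi^z_t+\vartheta\,\delta\xi^z$,
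$0\le\vartheta\le1$, are $O(\eta)$-close to $X_t$ in $C^1$, so they are uniformly
bi-Lipschitz. By \eqref{layer} and the transport formula for the regions they
enclose,
\begin{equation}\label{transport}
\begin{gathered}
\int_\cD\varphi\,\delta U\dd x=-2\int p(\mathrm dz)\int_0^1\mathrm d\vartheta
\int_\bS\varphi(\xi^{z,\vartheta})\,j^{z,\vartheta}\dd s,\\
j^{z,\vartheta}:=\det(\delta\xi^z,\partial_s\xi^{z,\vartheta})
=\ell(t)(\tau\cV+\delta h)+O(\eta\tau)+O(\Lambda^2\eta D),
\end{gathered}
\end{equation}
where $\cV$ is taken at time $t$. This holds for continuous $\varphi$ and, by
approximation, for $\varphi=G(x,\cdot)$.

For any grid interval, define the following function on $\bS$:
\begin{equation}\label{E}
E:=2\ell(t)G_t\,\delta h+\cT_t\,\delta q+\int_t^{t'}m(w-v)
-\lambda\int_t^{t'}\hat\ell^{-2}\hat h'' .
\end{equation}

\begin{lemma}\label{lE}
On a regular interval, for all $k$,
\begin{align}
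\|P_kE\|&\lesssim\tau b_k+\Lambda^3(\eta/k+\eps)D,\label{E1}\\
\|P_k\cT_t\delta q\|&\lesssim\Lambda a/k^2+\Lambda(\eta/k+\eps)D
+\eps^\nu\tau^{1/2}/k,\label{E2}\\
\Big|2\ell(t)\int_\bS\delta h\dd s-m(\delta\psi)\Big|
&\lesssim\eta\tau+\Lambda^2\eta D.\label{E3}
\end{align}
\end{lemma}

\begin{proof}
Estimate \eqref{E3} follows from $m(\delta u)=0$, \eqref{MS2}, and
\eqref{transport} with $\varphi=1$.

\emph{Step 1: gradient bounds.} By \eqref{path}, the function
$\Psi=\int_t^{t'}w+\delta B$ satisfies $\Delta\Psi=\delta U+\delta\psi$. With
$r=(\tau/\eps)^{1/2}\ge\eps$, write
\[
\nabla\Psi=\nabla e^{r^2\Delta}\Psi
-\int_0^{r^2}\nabla e^{\varsigma\Delta}(\delta\psi+\delta U)\dd\varsigma .
\]
By \eqref{mu}, the first term is
$O(\tau a/(\eps r)+\eps^\nu\tau^{1/2})=O(\eta\tau^{1/2})$. The term with
$\delta\psi$ is $O(ar)=O(\eta\tau^{1/2})$. The kernels of
$\int_0^{r^2}\nabla e^{\varsigma\Delta}\dd\varsigma$ and of $\nabla\Delta^{-1}$ on
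$\cD$ are $O(|x-y|^{-1})$. By \eqref{layer} and \eqref{incr}, $\delta U$ is an
average of bounded functions supported within distance $C(D+\tau)$ of the curves
$\xi_t^z$. Both operators therefore map $\delta U$ to $O(\Lambda(D+\tau))$. We
conclude that
\begin{equation}\label{grad}
\Big\|\nabla\int_t^{t'}w\Big\|+\|\nabla\Delta^{-1}\delta\psi\|
\lesssim\Lambda(D+\tau).
\end{equation}
We also have $\|\nabla\Delta^{-1}\delta\psi\|\lesssim a$, and
$\min\{a,\tau\}\le(a\tau)^{1/2}\le\eta\tau^{1/2}$. Hence
$\|\nabla\Delta^{-1}\delta\psi\|\lesssim\min\{a,\Lambda D\}$.

The function $\nabla\Delta^{-1}\delta\psi$ is log-Lipschitz with constant $O(a)$.
The second differences of $\xi_t^z$ with any step $r$ are $O(r^2+\eta r^{3/2})$.
So those of $(\Delta^{-1}\delta\psi)\circ\xi_t^z$ are
$O(ar^2\log(2+1/r)+\Lambda D\eta r^{3/2})$. Moreover $\cT_t\delta B$ has Lipschitz
norm $O(\eps^\nu\tau^{1/2})$. Now \eqref{E2} follows as in \eqref{LP}, using
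$\eps a\le D$.

\emph{Step 2: freezing the layer.} Let
$\mathcal R(t,t')=\int_t^{t'}(\hat\cT-\cT_t)w$. This vanishes if $\tau=\eps^3$.
For a grid point $t''$ between $t$ and $t'$,
\[
\mathcal R(t,t')=\mathcal R(t,t'')+\mathcal R(t'',t')
+(\cT_{t''}-\cT_t)\int_{t''}^{t'}w .
\]
By \eqref{incr}, \eqref{grad} and \eqref{quad} on the two subintervals, the last
term is $O(\eta\tau/\Lambda)$. Repeated bisection ends after $O(\Lambda)$
generations, and each generation contributes $O(\eta\tau/\Lambda)$ in total. So
$\|\mathcal R\|\lesssim\eta\tau$. By Lemma \ref{lstep} we may apply \eqref{GT} to
$\hat\cT\mu(u)$. Since also $|r^\eps|+\tau\lesssim\eta$, we obtain
\begin{equation}\label{step2}
\Big\|P_k\Big(\cT_t\int_t^{t'}w+\tau\lambda H(t)
-\lambda\int_t^{t'}\hat\ell^{-2}\hat h''\Big)\Big\|\lesssim\tau b_k .
\end{equation}

\emph{Step 3: the potential of $\delta U$.} Put $j=\ell(t)(\tau\cV+\delta h)$. We
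claim that
\begin{equation}\label{step3}
\|P_k(\cT_t\Delta^{-1}\delta U-2G_tj)\|\lesssim\eta\tau+\Lambda^3(\eta/k+\eps)D .
\end{equation}
By \eqref{transport}, $\cT_t\Delta^{-1}\delta U(s)$ is an average over
$z,z',\vartheta$ of
\[
2\int_\bS G\big(\xi_t^{z'}(s),\xi^{z,\vartheta}(s')\big)\,j^{z,\vartheta}(s')\dd s'.
\]
We make three replacements in this integral.

First replace $j^{z,\vartheta}$ by $j$. The single layer potential of a bounded
density on a bi-Lipschitz curve is bounded and log-Lipschitz. We use boundedness
for the error $O(\eta\tau)$ in \eqref{transport}, and \eqref{LP} for the error
$O(\Lambda^2\eta D)$. Both contributions are allowed in \eqref{step3}.

Next replace both curves by $\xi_t$. This moves them by at most
$r=C(D+\tau+\eps\Lambda^2)$, and changes the kernel by $O(r\Lambda)$ in
$L^1(\mathrm ds')$. To see this, use $|\nabla G|\lesssim|x-y|^{-1}$ where the two
points are at least $4r$ apart, and integrate each logarithm separately on the
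remaining set, which has measure $O(r)$. By \eqref{quad}, the resulting error is
$O(r\Lambda(D+\tau))=O(\eta\tau+\eps\Lambda^3D)$.

Finally replace $\xi_t$ by $X_t$. Up to a smooth function of the two points, the
kernel changes by
\[
\frac1{2\pi}\log\frac{|\xi_t(s)-\xi_t(s')|}{|X_t(s)-X_t(s')|}.
\]
Since $\|\xi_t-X_t\|_{C^{3/2}}\lesssim\eta$, the total change is $O(\eta)$ and its
$s$-derivative is $O(\eta|s-s'|^{-1/2})$. So the error has Lipschitz norm
$O(\eta(D+\tau))$. This proves \eqref{step3}.

To finish, insert
$\int_t^{t'}w=\Delta^{-1}\delta U+\delta q+\int_t^{t'}m(w)$ into \eqref{step2}.
Then \eqref{step3}, \eqref{MS2} and $\tau m(v(t))=\int_t^{t'}m(v)+O(\tau^2)$ give
\eqref{E1}.
\end{proof}

We now solve \eqref{E} for $\delta h$. Define
\[
I(t)=\hat h_t+\lambda\int_0^t\ell^{-3}|\partial|^3\hat h .
\]
Let $k^3\tau\le2$, and apply $\ell(t)^{-1}P_k\cN_t$ to \eqref{E}. The constant
term disappears. Replacing $\ell(t)^{-1}\hat\ell^{-2}\cN_t\hat h''$ by
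$-\ell^{-3}|\partial|^3\hat h$ costs $O(\eta\tau+\tau^2k^{3/2}\eta)=O(\eta\tau)$.
Thus on any grid interval
\begin{equation}\label{solve}
\|P_k\delta I\|\lesssim\|P_k\cN_t(E-\cT_t\delta q)\|
+k^{-1}\Big|\int_\bS\delta h\dd s\Big|+\eta\tau .
\end{equation}
Since $\eps k\lesssim1$, we also have
\begin{equation}\label{bk}
k\tau b_k\lesssim k\eta\tau+(\eta+(\eps k)^{1/2})\eta\tau^{1/2}.
\end{equation}
On a regular interval with $k^3\tau\le2$, Lemma \ref{lE} and \eqref{Nbound}
therefore give
\begin{equation}\label{key}
\|P_k\delta I\|\lesssim k\eta\tau+\Lambda^3\big(\eta+(\eps k)^{1/2}\big)D
+\Lambda a/k+\eps^\nu\tau^{1/2}.
\end{equation}

\begin{lemma}\label{ltime}
Every grid interval with $\tau\le2\tau_*$ satisfies
$D\le\Lambda^{13}\eta\tau^{1/2}$, and so is regular.
\end{lemma}

\begin{proof}
We use induction on the length. Lemma \ref{lstep} covers $\tau=\eps^3$. If the
claim holds for all shorter intervals, then $[t,t']$ is regular by the triangle
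inequality. Put
\[
r=\Lambda^3(\tau/\eps)^{1/2},\qquad k_\tau=\Lambda^{-8}\tau^{-1/3},\qquad
\Sigma=\sum_k\min\{1,kr\}\|P_k\delta h\| .
\]
By \eqref{boot}, the terms with $k>k_\tau$ sum to
$O(\Lambda^{12}\eta\tau^{1/2})$. For the $O(\Lambda)$ other terms we use
\eqref{key} and $\|P_k(\delta I-\delta h)\|\lesssim\tau k^{3/2}\eta$. Since
$\eps k_\tau\le\Lambda^{-8}$ and $ar=\Lambda^3\eta\tau^{1/2}$, we find
\[
\Sigma\lesssim\Lambda^{12}\eta\tau^{1/2}+\Lambda^{-1}D .
\]
Fix a small constant $r_0$. If $r\ge r_0$, then $\|\delta h\|\lesssim\Sigma$.

If $r<r_0$, then $\Sigma$ only controls the oscillation of $\delta h$ on intervals
of length $O(r)$, and we use the local balance of mass. In this case
$\tau\le\eps$, so $\tau\le\eta\tau^{1/2}$. Let $|\delta h|$ be maximal at $s_0$.
Let $\varphi\ge0$ be a standard bump function of height one and radius $r$,
centered at $\xi_t(s_0)$. Since $D+\tau+\eps\Lambda^2\lesssim r/\Lambda$, we have
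$\int\varphi(\xi^{z,\vartheta})\dd s\simeq r$. Hence \eqref{transport} yields
\[
\|\delta h\|\lesssim r^{-1}\Big|\int\varphi\,\delta U\Big|
+\Sigma+\tau+\Lambda^2\eta D .
\]
Testing \eqref{path} with $\varphi$ and using \eqref{mu}, we get
\[
\Big|\int\varphi\,\delta U\Big|\lesssim ar^2+r\eps^\nu\tau^{1/2}+\tau a/\eps
\lesssim r\Lambda^3\eta\tau^{1/2}.
\]
In both cases $D\lesssim\Lambda^{12}\eta\tau^{1/2}+\Lambda^{-1}D$, which closes
the induction for small $\eps$.
\end{proof}

\begin{lemma}\label{llow}
For $t\le T_\eps$ and $k\le k_*:=\eps^{-1}\Lambda^{-34}$,
\[
k^{3/2}\|P_kh_t\|\lesssim(K^{-1/6}+\Lambda^{-1})\eta(t),\qquad
\Big|\int_0^tm(w-v)\Big|\lesssim\eta(t).
\]
\end{lemma}

\begin{proof}
\emph{Step 1: long intervals.} Split a grid interval with $\tau>2\tau_*$ into $N$
grid intervals with lengths in $[\tau_*/2,2\tau_*]$, and index quantities at their
endpoints by $i=0,\dots,N$. On each piece $\Lambda^3D\lesssim\tau_*$, by Lemma
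\ref{ltime}. So the right sides of \eqref{E1} and \eqref{E3} are $O(\tau_*b_k)$
and $O(\tau_*\eta)$. Summation by parts gives
\[
\sum_{i<N}\cT_i(q_{i+1}-q_i)-\cT_0(q_N-q_0)
=\sum_{0<i<N}(\cT_i-\cT_{i-1})(q_N-q_i)=O(\eta\tau),
\]
because $\|\nabla(q_N-q_i)\|\lesssim a+\eps^\nu\lesssim\eta$ and
$\|\xi_i^z-\xi_{i-1}^z\|\lesssim\tau_*$. The terms with $\delta h$ in \eqref{E}
and \eqref{E3} are summed in the same way, since $\|h\|\lesssim\eta$, and since
$\ell(t)$ and $G_t:L^\infty\to L^\infty$ are Lipschitz in $t$. On the long
interval we obtain
\begin{equation}\label{long}
\|P_kE\|\lesssim\tau b_k,\qquad
\Big|\int_\bS\delta h\dd s\Big|\lesssim a+\eta\tau,\qquad
\|P_k\cT_t\delta q\|\lesssim(a+\eps^\nu\tau^{1/2})/k,
\end{equation}
where the last bound only uses the Lipschitz norm of $\delta q$.

Now average \eqref{E} over $\bS$ and use the case $k=1$ of \eqref{long}, or of
Lemma \ref{lE} for a short interval. This proves the second assertion at grid
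times. It follows for all times because $|m(w)|\lesssim1/\eps$.

\emph{Step 2: the linear equation.} Let $k\le k_*$. We claim that for all real
$0\le t<t'\le T_\eps$ with $t'-t\le k^{-3}$,
\begin{equation}\label{Ibound}
\|P_k(I(t')-I(t))\|\lesssim\eta(t')\big(k(t'-t)+\Lambda^{-1}k^{-3/2}\big).
\end{equation}
Take $t_1=t'$. For grid intervals with $k^3\tau\le2$ and $\tau\le2\tau_*$, the
bound follows from \eqref{key} and Lemma \ref{ltime}, since
$(\eps k)^{1/2}\le\Lambda^{-17}$. For $\tau>2\tau_*$ it follows from
\eqref{solve}, \eqref{bk} and \eqref{long}, since then
$a\le\eps^{1/8}\eta\tau^{1/2}$. Rounding $t$ and $t'$ down to the grid costs
$O(\eps^3k^{3/2}\eta)$, which is allowed. This proves \eqref{Ibound}.

By the definition of $I$ and variation of constants,
\[
P_k\hat h_t=\int_0^t\exp\Big(-\lambda|\partial|^3\int_\varsigma^t\ell^{-3}\Big)
\dd P_kI(\varsigma).
\]
On the range of $P_k$, with the supremum norm, the exponential has norm
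$O(e^{-ck^3(t-\varsigma)})$ and $|\partial|^3$ has norm $O(k^3)$. For $k=1$ we
use $t\le T$ here. Cut $[0,t]$, starting from $t$, into pieces of length
$\tau_k=(k^3+K)^{-1}$, and integrate by parts on each piece. By \eqref{Ibound},
\[
\|P_k\hat h_t\|\lesssim\sum_{i\ge0}e^{-(ck^3+K)i\tau_k}\,\eta(t)
\big(k\tau_k+\Lambda^{-1}k^{-3/2}\big).
\]
The geometric series is bounded, and $k^{5/2}\tau_k\le K^{-1/6}$. Finally, Lemma
\ref{lstep} gives $k^{3/2}\|h_t-\hat h_t\|\lesssim(\eps k)^{3/2}\eta(t)$.
\end{proof}

\subsubsection{Estimate for $Y$ near the interface}

For $y\in\R^2$ let $\cL_0=-\partial_2^2+f'(\theta(y_2))$ and
$\cL=\cL_0-\partial_1^2$. Since $\cL_0\theta'=0$ and $\theta'>0$, we have
$\cL_0\ge0$. The next result says that a slowly growing solution of the linearized
equation is close to an infinitesimal rigid motion of the front.

\begin{proposition}\label{Liou}
Let $R$ be large and $N=R^{144}$. Let $\phi$ be a continuous solution of
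$\partial_t\phi=\Delta(\cL\phi+g)$ on $[-N,0]\times\R^2$, with
$|\phi|+|g|\le e^R$. Assume that
\[
|\phi|\le1+|y_1|^{3/2}+|t|^{1/2},\qquad|g|\le N^{-5}\qquad\text{for }|y|\le N^2 .
\]
Then there are $c_1,c_2=O(1)$ such that
\[
|\phi(0,y)-(c_1+c_2y_1)\theta'(y_2)|\lesssim R^{-1}\qquad\text{for }|y|\le R .
\]
\end{proposition}

\begin{proof}
\emph{Step 1: the semigroup.} The operator
$\Delta\cL=-\Delta^2+\Delta(f'(\theta)\,\cdot\,)$ is a lower order perturbation of
$-\Delta^2$ whose coefficients have bounded derivatives of all orders. So
$\cS(t)=e^{t\Delta\cL}$ is an analytic semigroup on each $H^i(\R^2)$,
$i\in\mathbb Z$, and for $t>0$ it maps each of these spaces into all the others.
The kernel of $\nabla^ie^{-t\Delta^2}$ has norm $O(t^{-i/4}e^{Ct})$ in
$L^1(e^{|y|}\mathrm dy)$. By Duhamel's formula and the singular Gronwall lemma,
\begin{equation}\label{S1}
|\cS(t)\phi_0(y)|+t^{1/2}|\cS(t)\Delta\phi_0(y)|
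\lesssim e^{Ct}\sup_{y'}e^{-|y-y'|}|\phi_0(y')| .
\end{equation}

Let $\phi_0\in L^2$ and $\chi=\partial_t^i\partial_1^j\cS(t)\phi_0$ with
$i+j\ge1$. Then $\chi$ solves the homogeneous equation. It is a spatial derivative
of $L^2$ functions, so it lies in $\dot H^{-1}$, whose norm we write as
$|\cdot|_{-1}$. We have
\[
\frac{\mathrm d}{\mathrm dt}|\chi|_{-1}^2=-2\langle\cL\chi,\chi\rangle
\le-2\|\partial_1\chi\|_{L^2}^2\le-2|\partial_1^2\chi|_{-1}^2,\qquad
\frac{\mathrm d}{\mathrm dt}\langle\cL\chi,\chi\rangle=-2|\partial_t\chi|_{-1}^2 .
\]
The same identities show that $|\partial_1^2\chi|_{-1}$ and
$|\partial_t\chi|_{-1}$ are nonincreasing. Hence
\[
|\partial_1^2\chi(t+\tau)|_{-1}\le\tau^{-1/2}|\chi(t)|_{-1},\qquad
|\partial_t\chi(t+\tau)|_{-1}\le\tau^{-1}|\chi(t)|_{-1}.
\]
We iterate these bounds and use the smoothing property at both ends of the time
interval. For $t\ge1$ and each fixed $i\ge0$ this gives
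\begin{equation}\label{S2}
t^{i/2}\|\partial_1^{2i+1}\cS(t)\phi_0\|+t^i\|\partial_t^{i+1}\cS(t)\phi_0\|
\lesssim\|\phi_0\|_{L^2}.
\end{equation}
Integrating the case $i=0$ in time, and using that $\cS(\frac12)\Delta$ is bounded
on $L^2$, we also get
\begin{equation}\label{S3}
\|\cS(t)\Delta\phi_0\|\lesssim t\|\phi_0\|_{L^2},\qquad t\ge2 .
\end{equation}

\emph{Step 2: small derivatives.} Let
$\varphi(t)=\cS(t+N)\big(\mathbf 1_{|y|\le N^2}\phi(-N)\big)$. Its initial value
has $L^2$ norm $O(N^5)$. In Duhamel's formula for $\phi-\varphi$, the source in
$\{|y|\le N^2\}$ contributes $O(N^{-1})$, by \eqref{S1} and \eqref{S3}. By
\eqref{S1}, the data and the source outside this ball contribute
$O(e^{R+CN-N^2/2})$ on $\{|y|\le N\}$. Thus
\[
|\phi-\varphi|\lesssim N^{-1}\qquad\text{for }|y|\le N .
\]
Put $r=R^{18}=N^{1/8}$. For $|y_1|,|y_2|\le r$ and $-r^3\le t\le0$ we have
$|\varphi|\lesssim r^{3/2}$. On the same set, \eqref{S2} with $i=21$ gives
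$|\partial_1^{43}\varphi|\lesssim r^{-43}$ and
$|\partial_t^{22}\varphi|\lesssim r^{-66}$. We interpolate on intervals of length
$r$ in $y_1$ and of length $r^3$ in $t$. At $t=0$ this gives
\begin{equation}\label{small}
|\partial_1^2\varphi|+|\partial_1^4\varphi|+|\partial_t\varphi|
\lesssim r^{-1/2}=R^{-9}\qquad\text{for }|y_1|,|y_2|\le r .
\end{equation}

\emph{Step 3: an ordinary differential equation.} Fix $t=0$ and $|y_1|\le R$, so
that $|\varphi|\lesssim R^{3/2}$ for $|y_2|\le r$. The equation reads
\[
\partial_2^2(\cL_0\varphi-2\partial_1^2\varphi)
=\partial_t\varphi-f'(\theta)\partial_1^2\varphi+\partial_1^4\varphi .
\]
By \eqref{small}, $\cL_0\varphi=\alpha_0+\alpha_1y_2+O(R^{-1})$ for
$|y_2|\le R^4$, with $\alpha_0,\alpha_1$ independent of $y_2$. Testing with unit
bump functions at the two ends of this interval gives
$|\alpha_1|\lesssim R^{-5/2}$. Testing with $\theta'$ times an even cutoff at
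scale $R^4$ gives $|\alpha_0|\lesssim R^{-1}$. Hence
$|\cL_0\varphi|\lesssim R^{-1}$ for $|y_2|\le3R$, and consequently
$|\partial_2\varphi|\lesssim R^{3/2}$ there.

The Wronskian $\varpi=\theta'\partial_2\varphi-\theta''\varphi$ satisfies
$\partial_2\varpi=-\theta'\cL_0\varphi$. Integrating inwards from $y_2=\pm2R$
gives $|\varpi|\lesssim R^{-1}\theta'$ for $|y_2|\le R$. Since
$\partial_2(\varphi/\theta')=\varpi/\theta'^2$, a second integration gives
\[
\varphi(y)=\varphi(y_1,0)\,\theta'(y_2)/\theta'(0)+O(R^{-1}),\qquad|y_2|\le R .
\]
By \eqref{small}, $\varphi(y_1,0)$ is affine on $|y_1|\le R$ up to $O(R^{-7})$.
Its values at $y_1=0$ and $y_1=1$ are $O(1)$, which bounds the coefficients.
\end{proof}

From now on $R=\Lambda^{40}$ and $a_*=\Lambda^{-27}a$. We call a quantity
\emph{negligible} if it is $O(\eps^ca)$ for some $c>0$. Examples are $\eps$, $a^2$
and $\eps^{\nu+1/2}$, also after multiplication by any power of $\Lambda$.

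\begin{lemma}\label{lnear}
For each $t_0\in[0,t_1]$ there is a smooth function $h^*$ with
\[
\|h^*-h_{t_0}\|\lesssim\eps a,\qquad
\eps\|(h^*)''\|+\eps^2\|(h^*)'''\|\lesssim a_*,
\]
such that $|Y(t_0)-U_{t_0}[h^*]|\lesssim a_*$ on
$\{|\rho-h_{t_0}(s)|\le\eps R\}$.
\end{lemma}

\begin{proof}
Fix $s_0$ and let $x_0=\xi_{t_0}(s_0)$. Let $y$ be the coordinates of
$(x-x_0)/\eps$ along the tangent and the outer normal of $\xi_{t_0}$, and write
time as $t_0+\eps^3t$. Consider $\phi=Y-\theta(y_2)$ on the set $|y|\le N^2$,
$-N\le t\le0$, where $N=R^{144}$.

At time $t_0$, the $C^{3/2}$ bound on $h_{t_0}$ and Taylor's formula give
$|d/\eps-y_2|\lesssim a|y|^{3/2}$. This is less than $1$, and $\theta'$ decays
exponentially. Hence $|\phi(0,y)|\lesssim a(1+|y_1|^{3/2})$. By \eqref{incr} and
Lemmas \ref{lstep} and \ref{ltime},
$\|\phi(t)-\phi(0)\|\lesssim\Lambda^{13}a(1+|t|^{1/2})$. By \eqref{Y},
\[
\partial_t\phi=\Delta(\cL\phi+\tilde g),\qquad
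\tilde g=f(Y)-f(\theta)-f'(\theta)\phi+g .
\]
Both $\phi$ and $\tilde g$ are bounded on the whole plane, and $\tilde g$ is
negligible on our set. So Proposition \ref{Liou} applies to $\phi/a'$ with
$a'=C\Lambda^{13}a$. Since $a'/R\lesssim a_*$, it gives
$Y(t_0)=\theta\big(y_2+a'(c_1+c_2y_1)\big)+O(a_*)$ for $|y|\le R$. Normalizing the
gradient of the argument causes a negligible error. Returning to the coordinates
$(s,\rho)$ causes another, of size $O(\eps R^2)$. Thus, for $|x-x_0|\le\eps R$,
\begin{equation}\label{flat}
Y(t_0)=\theta\Big(\frac{\beta_0}\eps\big(\rho-\rho_0-\rho_1(s-s_0)\big)\Big)+O(a_*),
\qquad\beta_0=\Big(1+\frac{\rho_1^2}{J(s_0,h_{t_0}(s_0))^2}\Big)^{-1/2},
\end{equation}
with constants $\rho_0=h_{t_0}(s_0)+O(\eps a')$ and $\rho_1=O(\eta)$ that depend on
$s_0$.

Let $\tilde h(s)$ be the smallest zero of $Y(t_0,\Phi_{t_0}(s,\cdot))$ in the tube.
It is lower semicontinuous, and $\|\tilde h-h_{t_0}\|\lesssim\eps a$ by
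\eqref{boot}. Let $h^*$ be its convolution with a standard even mollifier
supported in $[-\eps,\eps]$. Since $\|h_{t_0}''\|\lesssim a/\eps$, we have
$\|h^*-h_{t_0}\|\lesssim\eps a$. By \eqref{flat},
$\tilde h(s)=\rho_0+\rho_1(s-s_0)+O(\eps a_*)$ for $|s-s_0|\le\eps$. Hence at
$s_0$,
\[
\eps^{-1}|h^*-\rho_0|+|(h^*)'-\rho_1|+\eps|(h^*)''|+\eps^2|(h^*)'''|\lesssim a_* .
\]
In particular the factor $\beta$ belonging to $h^*$ equals $\beta_0+O(a_*)$ at
$s_0$. The last assertion now follows from \eqref{flat} on the line $s=s_0$.
\end{proof}

\subsubsection{Estimate for $Y$ away from the interface}

\begin{lemma}\label{lfar}
The function $h^*$ of Lemma \ref{lnear} for $t_0=t_1$ satisfies
$\|Y(t_1)-U_{t_1}[h^*]\|\lesssim\Lambda^{-9}a$.
\end{lemma}

\begin{proof}
We measure length in units of $\eps$ and time in units of $\eps^3$. Let
$\varrho(t,y)$ be the distance from $y$ to $\xi_t$ and its mirror images. By Lemmas
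\ref{lstep} and \ref{ltime}, it changes by at most $1$ during a time $R$. Where
$\varrho\ge2\Lambda^2$, the function $V=Y-\sgn Y$ satisfies $|V|\le2a$ and
\[
(\partial_t+\Delta^2-2\Delta)V=\Delta g_1,\qquad g_1=f(Y)-2V+g,
\]
and $g_1$ is negligible there.

Suppose that $\varrho(t,y)\ge R/4$. Then $\sgn Y$ is constant on the cylinder
$\{t-R^{1/2}\le t'\le t,\ |y'-y|\le R/8\}$. With this constant in place of
$\sgn Y$, the equation holds on the whole plane, with bounded $V$ and $g_1$. Apply
Duhamel's formula from time $t-R^{1/2}$. As in \eqref{S1}, everything outside the
cylinder contributes $O(e^{CR^{1/2}-R/8})$ near $y$. This is negligible, and so is
the contribution of the source inside. The data inside contribute a function with
gradient $O(aR^{-1/4})$, since $\nabla e^{\tau(2\Delta-\Delta^2)}$ has norm
$O(\tau^{-1/2})$ on $L^\infty$. So the oscillation of $V(t)$ on the ball of radius
$2$ around $y$ is $O(\Lambda^{-10}a)$.

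Let $\zeta$ be a mollifier supported in the unit ball. Put $V_1=\zeta*\zeta*V$ and
$g_2=\zeta*g_1-\Delta\zeta*V$. Where $\varrho\ge R/4$, we have shown that
\[
(\partial_t-2\Delta)V_1=\Delta\zeta*g_2,\qquad
|g_2|+|V_1-V|\lesssim\Lambda^{-10}a .
\]
Let $\mathcal C$ be the closure of the set where $\varrho\ge R/2$ and
$0\le t\le t_1/\eps^3$. It is compact modulo the periods. Set $g_2=0$ at spatial
distance more than $1$ from $\mathcal C$, and define
\[
V_2(t)=\int_0^te^{2(t-\varsigma)\Delta}\Delta\zeta*g_2(\varsigma)\dd\varsigma .
\]
Since $\|e^{2\tau\Delta}\Delta\zeta\|_{L^1}\lesssim(1+\tau)^{-1}$ and
$t\le T/\eps^3$, we have $\|V_2\|\lesssim\Lambda^{-9}a$.

The function $V_1-V_2$ solves the heat equation in the interior of $\mathcal C$.
On the initial boundary $V=0$. On the lateral boundary $|\varrho-R/2|\le1$, so
$|V|\lesssim a_*$ by Lemma \ref{lnear} at the corresponding time. The maximum
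principle gives $|V|\lesssim\Lambda^{-9}a$ on $\mathcal C$. At the final time,
$U_{t_1}[h^*]=\sgn Y$ where $\varrho\ge R/2$, and Lemma \ref{lnear} covers the
remaining points.
\end{proof}

\subsubsection{Final step: $T_\eps=T'$}

Take $t_1=T_\eps$, and let $h^*$ be as in Lemma \ref{lfar}. For $k\le k_*$, Lemmas
\ref{llow} and \ref{lnear} give
\[
k^{3/2}\|P_kh^*\|\lesssim(K^{-1/6}+\Lambda^{-1})\eta+k_*^{3/2}\eps a
\lesssim(K^{-1/6}+\Lambda^{-1})\eta .
\]
For $k>k_*$, Lemma \ref{lnear} gives
\[
k^{3/2}\|P_kh^*\|\lesssim k_*^{-1/2}\|(h^*)''\|\lesssim\Lambda^{-10}\eta .
\]
The other two terms of $\|h^*\|_\eps$ are $O(\Lambda^{-27}\eta)$. Together with
Lemma \ref{lfar}, this yields
\[
\mathcal E(T_\eps)\le C(K^{-1/6}+\Lambda^{-1})\,\eta(T_\eps),
\]
with $C$ independent of $K$. Choose $K$ with $CK^{-1/6}\le\frac14$, and then take
$\eps$ small. We get $\mathcal E(T_\eps)\le\frac12\eta(T_\eps)$. Since $\mathcal E$
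is continuous, $T_\eps=T'$. Proposition \ref{det} now follows from \eqref{boot}
and Lemma \ref{llow}, and the proof of Theorem \ref{main} is complete.\qed

\subsection{Higher order estimates for large $\sigma$}

The rate in Theorem \ref{main} stops improving at $\sigma=\frac12$. For large
$\sigma$ one can compare with $u_A^\eps$ instead. We record that the energy method
of \cite{ABK,BYZ}, combined with Lemma \ref{lZ}, improves each of the three bounds
in the main theorem of \cite{BYZ}.

We use the following facts from \cite[Theorems 2.1 and 4.12, Proposition 3.1]{ABC},
in the form recalled in \cite{BYZ}. The function $u^\eps_A$ is uniformly bounded.
It solves $\partial_tu_A^\eps=\Delta w_A^\eps$ with
$w_A^\eps=\mu(u_A^\eps)+r_A^\eps$ and Neumann conditions, and one can arrange
$\|r_A^\eps\|\lesssim\eps^\sigma$. Finally, for $\phi\in H^1$ of mean zero,
\[
\mathcal Q(\phi):=\int_\cD\eps|\nabla\phi|^2+\eps^{-1}f'(u_A^\eps)\phi^2
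\ge-C\|\phi\|_{H^{-1}}^2 .
\]

\begin{proposition}
Let $\frac{13}2<\nu<\sigma$ and $u_0^\eps=u_A^\eps(0)$. With probability at least
$1-\exp(-\eps^{\nu-\sigma})$, uniformly on $[0,T]$,
\[
\|u^\eps-u_A^\eps\|_{H^{-1}}+\eps^2\|u^\eps-u_A^\eps\|_{L^\infty}
+\eps^3\|w^\eps-w_A^\eps\|_{H^{-2}}\lesssim\eps^{\nu-3/2}.
\]
\end{proposition}

\begin{proof}
Work on the event of Lemma \ref{lZ}, and let $\phi=u^\eps-u_A^\eps-Z^\eps$. As
long as $\|\phi\|\le\eps^3/\Lambda$,
\[
\partial_t\phi=\Delta\big(-\eps\Delta\phi+\eps^{-1}f'(u_A^\eps)\phi+\eps^{-1}g\big),
\qquad|g|\lesssim\phi^2+\eps^{\nu+1/2}.
\]
Since $f'\ge-1$, interpolation gives
$\mathcal Q(\phi)\ge\eps^{-1}\|\phi\|_{L^2}^2-\eps^{-3}\|\phi\|_{H^{-1}}^2$. A
convex combination with the spectral estimate gives
$\mathcal Q(\phi)\ge\eps^2\|\phi\|_{L^2}^2-C\|\phi\|_{H^{-1}}^2$. Testing the
equation with $-\Delta^{-1}\phi$ therefore yields
\[
\frac{\mathrm d}{\mathrm dt}\|\phi\|_{H^{-1}}^2
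\lesssim\|\phi\|_{H^{-1}}^2+\eps^{2\nu-3},
\]
so $\|\phi\|_{H^{-1}}\lesssim\eps^{\nu-3/2}$. Now use Duhamel's formula for
$\eps\Delta^2$ over a time $c\eps^3$, or from time $0$ if $t<c\eps^3$. It gives
\[
\|\phi(t)\|\le C_c\,\eps^{-2}\eps^{\nu-3/2}
+Cc^{1/2}\Big(\sup_{[0,t]}\|\phi\|+\eps^{\nu+1/2}\Big).
\]
For small $c$ we get $\|\phi\|\lesssim\eps^{\nu-7/2}=o(\eps^3/\Lambda)$. So these
bounds hold up to time $T$, and the three estimates follow.
\end{proof}

\section{Sharp interface limit for the divergence-type noise}\label{s5}

Let $W$ now be a cylindrical Wiener process on $L_0^2(\cD;\R^2)$, and let
$\zeta_\delta$ be a standard mollifier at a scale $\delta\in(0,\frac12)$. The
regularized divergence-type noise $\cW^\delta$ is given by
$\langle\cW^\delta_t,\varphi\rangle=-\langle W_t,\nabla\zeta_\delta*\varphi\rangle$.
Following \cite{BYZ}, consider
\begin{equation}\label{div}
\mathrm du^{\eps,\delta}=\Delta w^{\eps,\delta}\dd t+\eps^\sigma\dd\cW^\delta,
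\qquad
w^{\eps,\delta}=\mu(u^{\eps,\delta})-\frac3\eps c^{\eps,\delta}u^{\eps,\delta},
\end{equation}
with Neumann conditions. The renormalization function $c^{\eps,\delta}(t,x)$ is
the variance of $\eps^\sigma\int_0^te^{-\eps(t-t')\Delta^2}\dd\cW_{t'}^\delta$. We
only use that it is continuous and satisfies
\begin{equation}\label{c}
\|c^{\eps,\delta}\|\lesssim\eps^{2\sigma-1}|\log\delta|,
\end{equation}
see \cite[Section 5.2]{BYZ}.

\begin{theorem}\label{tdiv}
Let $\iota>0$, $\eps^\iota\lesssim\delta^2$ and $\sigma>\max\{1,\iota/2\}$. Then
Theorem \ref{main} holds for the solution $(u^{\eps,\delta},w^{\eps,\delta})$ of
\eqref{div}, with
\[
\sigma_0=\min\Big\{\frac12,\ \sigma-\frac\iota2,\ 2\sigma-2\Big\}.
\]
\end{theorem}

\begin{proof}
We have $m(\cW^\delta)=0$ and
$\|\nabla\zeta_\delta*\varphi\|_{L^2}\lesssim\delta^{-1}\|\varphi\|_{L^2}$. So
$\eps^\sigma\cW^\delta=\eps^{\sigma-\iota/2}\cW$, where $\cW$ has covariance
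$O(1)$ on $L^2_0$, and Lemma \ref{lZ} applies with $\sigma-\iota/2$ in place of
$\sigma$. Fix $\nu\in(\gamma,\sigma_0)$ and decompose the solution as in the proof
of Theorem \ref{main}, adding $-3c^{\eps,\delta}u^{\eps,\delta}/\eps$ to $r^\eps$.
By \eqref{c}, this term is
$O(\eps^{2\sigma-2}\Lambda|u^{\eps,\delta}|)=O(\eps^\nu(1+u^2))$. Hence
Proposition \ref{det} applies, and (i)--(iii) follow as before.
\end{proof}

\begin{remark}
The condition $\sigma>1$ comes only from the renormalization term. If this term is
omitted from \eqref{div}, the same proof works for all $\sigma>\iota/2$. We do not
claim that the thresholds in this section are optimal.
\end{remark}

\end{document}
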